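\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{resulta}{Theorem A}
\newtheorem*{resultb}{Theorem B}
\newtheorem*{resultc}{Corollary C}
\newtheorem*{resultd}{Theorem D}
\newtheorem*{resulte}{Corollary E}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{counterexample}[theorem]{Counterexample}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\lgth}{lg}
\newcommand{\Ha}{\mathrm{Ha}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\fp}{\mathbb{F}_p}
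\newcommand{\oo}{\mathcal{O}}
\newcommand{\Mbar}{\overline{\mathcal{M}}}

\begin{document}

\title{Purity of \'etale covers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X\to S$ be a smooth projective morphism, and let $G$ be a finite group whose order need not be invertible on $S$. We show that the scheme parametrizing the \'etale $G$-covers of the fibers is affine over $S$. The same holds for tame covers. Hence the stratifications of $S$ by finite quotients of the fundamental group are pure, and over any noetherian base the fundamental group jumps in codimension one. This is a non-abelian counterpart of the purity theorems of de Jong--Oort and Vasiu. We give applications to the extension of covers over singular bases and to the reduction of Hurwitz spaces.
\end{abstract}

\maketitle

\section*{Introduction}

\subsection*{Background and motivation}

Many discrete invariants of a family in characteristic $p$ can only jump along divisors. For the Newton polygon this is the purity theorem of de Jong and Oort \cite{dJO}. Vasiu \cite{Vas} proved the stronger statement that every Newton stratum is affine over the base. Nicole, Vasiu and Wedhorn \cite{NVW} did the same for the isomorphism class of a truncated Barsotti--Tate group when $p\geq 5$.

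These invariants are linear in nature. The basic non-linear invariant of a smooth projective family $f\colon X\to S$ is the \'etale fundamental group of its geometric fibers. By Grothendieck's specialization theorem \cite[X]{SGA1}, the group of a special fiber is a quotient of that of a general fiber, and the two have the same prime-to-$p$ quotient. The group itself does change. By work of Pop--Sa\"{\i}di \cite{PS}, Raynaud \cite{Ray} and Tamagawa \cite{Tam}, it changes whenever a non-isotrivial curve of genus at least two specializes to a smooth curve over $\overline{\mathbb F}_p$. This raises the following question.

\medskip
\noindent\emph{Does purity hold for the fundamental group and for its finite quotients?}
\medskip

Two cases are classical. First, the $\zz/p$-covers of a family of curves in characteristic $p$ are parametrized by the kernel of $F-1$ on the vector bundle $R^1f_*\oo_X$. This kernel is affine over $S$, which gives the purity of the $p$-rank; see \cite{LV} for general results of this kind. No such equations are available for, say, a non-abelian simple group of order divisible by $p$.

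Second, if $S$ is regular, then the Zariski--Nagata theorem shows that the first jump occurs in codimension one. This argument cannot be iterated, because closures of strata are singular in general. Nor does it apply to an individual cover, which is usually defined only over a ramified, possibly singular, finite extension of $S$. Over normal bases there is Stix's criterion \cite{Sti} for extending a family of curves, but it assumes that the monodromy is unramified.

We answer the question affirmatively, in Vasiu's strong form, for all finite groups and all bases, including those of mixed characteristic. We know of no earlier result of this kind for general groups and singular bases, even for curves.

\subsection*{Results}

Let $f\colon X\to S$ be smooth and projective with geometrically connected fibers. Let $D\subset X$ be a relative normal crossings divisor, possibly empty, and put $X^\circ=X\setminus D$. For $s\in S$ let $\pi_s$ be the tame fundamental group of the geometric fiber of $X^\circ$ over $s$. If $D=\varnothing$, this is the full \'etale fundamental group.

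Fix a finite group $G$ and a section $x$ of $X^\circ\to S$. The tame $G$-torsors on the fibers, trivialized at $x$, are parametrized by an \'etale $S$-scheme $H$. Its geometric fiber over $s$ is the finite set $\Hom(\pi_s,G)$ of continuous homomorphisms. It is finite over $S$ if $|G|$ is invertible on $S$, but not in general.

\begin{resulta}
The morphism $H\to S$ is affine.
\end{resulta}

Let $\pi_s^G$ be the quotient of $\pi_s$ by the intersection of the kernels of all homomorphisms $\pi_s\to G$. It is a finite group. For $G=\zz/p$ it records the $p$-rank, and as $G$ runs through the symmetric groups these quotients approximate $\pi_s$. For a finite group $\Gamma$ put
\[
S_\Gamma=\{s\in S:\ \pi_s^G\cong\Gamma\}.
\]
The next two statements do not require a section.

\begin{resultb}
Let $S$ be noetherian. Then $S_\Gamma$ is locally closed, and with its reduced structure it is affine over $S$.
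\end{resultb}

\begin{resultc}
Let $S$ be noetherian and irreducible with generic point $\eta$. Then the set of all $s\in S$ with $\pi_s\not\cong\pi_\eta$ is a union of at most countably many irreducible closed subsets of codimension one.
\end{resultc}

More precisely, the kernel of a specialization homomorphism is generated by the kernels of specializations in codimension one (Corollary \ref{kernel}).

The Zariski--Nagata theorem fails on singular schemes. Theorem A shows that for a smooth projective family it fails only because of the base.

\begin{resultd}
Let $S$ be noetherian and normal, and let $W\subset S$ be an open subset whose complement has codimension at least two. A tame $G$-torsor $Y$ over $X^\circ_W$ extends to a tame $G$-torsor over $X^\circ$ if and only if $x^*Y$ extends to a $G$-torsor over $S$.
\end{resultd}

Finally, bad reduction of covers is never confined to special curves.

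\begin{resulte}
Let $S$ be normal, flat and of finite type over $\zz$, and let $\overline H$ be the normalization of $S$ in $H_\qq$. Then $H$ is open in $\overline H$, and $\overline H\setminus H$ is a union of irreducible components of fibers $\overline H_{\fp}$. Each of them maps onto an irreducible component of $S_{\fp}$.
\end{resulte}

The main step is the construction of a Hasse invariant for a cover of curves $Y\to X$ of degree $d$. It is a section of $\kappa_Y\otimes\kappa_X^{-d}$, where $\kappa$ is the Deligne self-pairing of the logarithmic dualizing sheaf of the stable model. It vanishes exactly where the cover has bad reduction, and the ampleness of $\kappa$ then gives affineness.

Cutting out a stratum by a section of an ample bundle is familiar from the Hasse invariants of Ekedahl--Oort strata \cite{Box,GK}. Our local computation is in the spirit of the degree-minimizing property of stable limits \cite{WX}. For the behavior of models under finite covers see \cite{LL}.

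Smoothness of $f$ cannot be weakened to flatness with normal fibers, and $G$ cannot be replaced by an arbitrary finite group scheme (Counterexamples \ref{ex1} and \ref{ex2}). Projectivity is used to pass to curves. We do not treat smooth proper families that are not locally projective.

\subsection*{Content}

Section 1 collects the known facts that we use. Section 2 constructs the Hasse invariant and treats curves. Section 3 proves Theorem A and gives the counterexamples. Section 4 proves Theorem B and Corollary C. Section 5 contains the applications, among them Theorem D and Corollary E.

\section{Preliminaries: covers, affine morphisms and stable curves}

\subsection*{The scheme of covers}

Let $(X,D,x)$ and $G$ be as in the introduction. For an $S$-scheme $T$, let $H(T)$ be the set of isomorphism classes of pairs $(Y,y)$. Here $Y$ is a $G$-torsor over $X^\circ_T$ that is tamely ramified along $D_T$ relative to $T$, and $y$ is a section of $x_T^*Y$. Such pairs have no non-trivial automorphisms.

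Grothendieck's specialization theory \cite[X, \S2 and XIII, \S2]{SGA1} can be stated as follows.

\begin{prop}\label{groth}
The functor $H$ is represented by a separated \'etale $S$-scheme of finite presentation, with geometric fibers $\Hom(\pi_s,G)$. If $t$ specializes to $s$, then the specialization homomorphism $\pi_t\to\pi_s$ is surjective, and it induces the corresponding map between the fibers of $H$. The scheme $H$ is finite over $S$ if $|G|$ is invertible on $S$.
\end{prop}

By definition the formation of $H$ commutes with base change.

Let $V$ be a discrete valuation ring over $S$ with fraction field $L$. The local ring of $X_V$ at the generic point $\xi$ of its special fiber is a discrete valuation ring. So it makes sense to say that a torsor over $X^\circ_L$ is unramified at $\xi$.

\begin{lemma}\label{crit}
A point $(Y,y)\in H(L)$ extends to a point of $H(V)$ if and only if $Y$ is unramified at $\xi$.
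\end{lemma}

\begin{proof}
Necessity is clear. If $Y$ is unramified at $\xi$, then it extends to a torsor over the regular scheme $X^\circ_V$ by the Zariski--Nagata theorem. The extension is tame at the generic points of $D_V$. By Abhyankar's lemma it is therefore tame relative to $V$ \cite[XIII, 2.3 and \S5]{SGA1}. Its pullback along $x$ is finite over $V$, so $y$ extends as well.
\end{proof}

\begin{definition}
Let $S$ be noetherian, integral and normal with function field $K$, and let $\phi\in H(K)$. The connected component of $H$ containing $\phi$ is separated, \'etale and birational over $S$. By Zariski's main theorem it maps isomorphically onto an open subscheme $U_\phi\subset S$. We call $U_\phi$ the \emph{good locus} of $\phi$.
\end{definition}

The good locus commutes with dominant base change between noetherian integral normal schemes. By Lemma \ref{crit}, a dominant morphism $\Spec V\to S$ factors through $U_\phi$ if and only if the pullback of $\phi$ is unramified at $\xi$.

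This determines $U_\phi$. Indeed, every non-generic point of a noetherian integral scheme is the center of a discrete valuation ring of its function field \cite[II, 7.1.7]{EGA}.

\subsection*{Affine morphisms}

Affineness of a morphism can be checked after a faithfully flat quasi-compact base change. We also need the following two facts \cite[II, 6.7.1 and IV, 21.12.7]{EGA}. The first is Chevalley's theorem.

\begin{lemma}\label{aff}
Let $S$ be noetherian.
\begin{enumerate}
\item[(i)] Let $T'\to T$ be a finite surjective morphism of separated $S$-schemes of finite type. If $T'$ is affine over $S$, then so is $T$.
\item[(ii)] If $U\subset S$ is a dense open subscheme that is affine over $S$, then every irreducible component of $S\setminus U$ has codimension one.
\end{enumerate}
\end{lemma}

In particular, a separated $S$-scheme of finite type is affine over $S$ if it becomes so after a finite surjective base change.

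\subsection*{Stable curves}

For a stable pointed curve $C\to T$ we write $\omega_C$ for the relative dualizing sheaf \emph{twisted by the marked sections}. It is ample on the fibers. Let
\[
\kappa_C=\langle\omega_C,\omega_C\rangle
\]
be its Deligne self-pairing \cite[\S6]{Del}, \cite{MB}. This is a line bundle on $T$ whose formation commutes with base change.

Suppose that $T$ is integral and that the generic fiber is smooth. Let $\alpha,\beta$ be non-zero rational sections of $\omega_C$ whose divisors are disjoint on the generic fiber. They define a non-zero rational section $\langle\alpha,\beta\rangle$ of $\kappa_C$. If $T$ is the spectrum of a discrete valuation ring, then
\begin{equation}\label{pairing}
\ord\langle\alpha,\beta\rangle=(\dv\alpha\cdot\dv\beta).
\end{equation}
The intersection number may be computed after pullback to any regular model dominating $C$.

Let $\Mbar_{h,m}$ be the stack over $\zz$ of stable curves of genus $h$ with $m$ marked points.

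\begin{theorem}[Mumford, Cornalba]\label{ample}
Let $Z$ be a scheme with a finite morphism $Z\to\Mbar_{h,m}$, and let $C\to Z$ be the corresponding family. Then $\kappa_C$ is ample on $Z$.
\end{theorem}

See \cite{Mum,Cor}. We recall why this holds in every characteristic. On $\Mbar_h$ the class $11.2\,\lambda-\delta$ is ample by \cite[\S5]{Mum}, and $\lambda$ is semiample by \cite[V.2]{FC}. Hence $\kappa=12\lambda-\delta$ is ample. The pointed case follows by attaching a fixed curve of genus two at each marked point. This is a finite morphism of moduli stacks \cite{Knu}, and it pulls $\kappa$ back to $\kappa$. Finally, $Z$ is proper over $\zz$, so ampleness can be checked on geometric fibers.

\section{A Hasse invariant for covers of curves}

We begin over a discrete valuation ring $V$ with fraction field $L$ and uniformizer $\varpi$. Suppose that we are given:
\begin{itemize}
\item a smooth stable pointed curve $(X,D)$ over $V$;
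\item a stable pointed curve $(Y,E)$ over $V$ with smooth generic fiber;
\item a finite Galois cover $\rho\colon Y_L\to X_L$ of degree $d$ that is \'etale outside $D_L$ and tame along $D_L$, such that $E_L$ is the reduced preimage of $D_L$.
\end{itemize}
By tameness, pullback of differentials is an isomorphism $\rho^*\omega_{X_L}\to\omega_{Y_L}$. Choose non-zero rational sections $\alpha,\beta$ of $\omega_{X_L}$ with disjoint divisors, and put
\begin{equation}\label{hasse}
\Ha=\langle\rho^*\alpha,\rho^*\beta\rangle\otimes\langle\alpha,\beta\rangle^{-d}.
\end{equation}
This is a non-zero rational section of $\kappa_Y\otimes\kappa_X^{-d}$.

\begin{prop}\label{local}
We have $\ord\Ha\geq0$. Equality holds if and only if $\rho$ is unramified at the generic point $\xi$ of the special fiber of $X$.
\end{prop}

\begin{proof}
The closure of the graph of $\rho$ in $Y\times_VX$ has smooth generic fiber, so it has a desingularization $Y'$ \cite[8.3.51]{Liu}. We obtain a birational morphism $a\colon Y'\to Y$ and a morphism $b\colon Y'\to X$ extending $\rho$. Put
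\[
A=a^*\omega_Y,\qquad B=b^*\omega_X.
\]
Both bundles have non-negative degree on every component of the special fiber $F$ of $Y'$. The degree of $A$ is zero exactly on the components contracted by $a$. The degree of $B$ is zero exactly on those contracted by $b$.

Pullback of differentials identifies $A$ and $B$ on the generic fiber. Hence $A=B(R)$ for a divisor $R$ supported on $F$. Explicitly,
\[
a^*\dv(\rho^*\gamma)=b^*\dv(\gamma)+R
\]
for every non-zero rational section $\gamma$ of $\omega_X$. The projection formula gives
\[
(b^*\dv\alpha\cdot b^*\dv\beta)=d\,(\dv\alpha\cdot\dv\beta).
\]
Together with \eqref{pairing} this yields
\begin{equation}\label{order}
\ord\Ha=2\,R\cdot B+R^2=R\cdot A+R\cdot B.
\end{equation}
Recall that $F$ is connected. So the intersection form on divisors supported on $F$ is negative semidefinite, and only rational multiples of $F$ have square zero \cite[9.1.23]{Liu}.

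\smallskip
\emph{Claim: $R$ is effective.}

First let $\zeta$ be the generic point of a component of $F$ that is not contracted by $a$. Near $\zeta$ the map $a$ is an isomorphism, $Y'$ is smooth over $V$, and $A=\Omega^1_{Y'/V}$. At $b(\zeta)$ the sheaf $\omega_X$ has a generator of the form $dz$ or $dz/z$, with $z$ a regular function. The pullback of $dz$ is regular at $\zeta$. In the second case write $b^*z=\varpi^eu$, where $u$ is a unit at $\zeta$. Then the pullback of $dz/z$ is $du/u$, which is again regular. Hence the coefficient of $R$ at $\zeta$ is non-negative.

Now write $R=R_+-R_-$ with effective divisors having no common component. We have just shown that $a$ contracts $R_-$. Therefore
\[
R\cdot R_-=(A-B)\cdot R_-=-B\cdot R_-\leq0.
\]
On the other hand,
\[
R\cdot R_-=R_+\cdot R_--R_-^2\geq-R_-^2\geq0.
\]
So $R_-^2=0$, and $R_-$ is a multiple of $F$. Since it is contracted by $a$, it is zero. This proves the claim.

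\smallskip
By the claim, both terms on the right of \eqref{order} are non-negative. Thus $\ord\Ha\geq0$.

Suppose that $\ord\Ha=0$. Then $R\cdot A=R\cdot B=0$, and so $R^2=R\cdot(A-B)=0$. Hence $R$ is a multiple of $F$. As $F\cdot A>0$, we get $R=0$ and $A=B$. In particular, a component of $F$ that dominates the special fiber of $X$ is not contracted by $a$. At the generic point of such a component, the equality $A=B$ says that $b^*\Omega^1_{X/V}\to\Omega^1_{Y'/V}$ is an isomorphism. So $b$ is unramified at all points above $\xi$. Since $Y'$ is normal and $b$ is finite over $\xi$, this means that $\rho$ is unramified at $\xi$.

Conversely, suppose that $\rho$ is unramified at $\xi$. As in Lemma \ref{crit}, the normalization of $X$ in $Y_L$ is then a tame cover of $(X,D)$. By Abhyankar's lemma it is smooth over $V$, and the reduced preimage of $D$ is \'etale over $V$. It is thus a stable model of $(Y_L,E_L)$, so it coincides with $Y$. Tameness gives $\rho^*\omega_X=\omega_Y$ over $V$. Hence $R=0$ and $\ord\Ha=0$.
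\end{proof}

\begin{theorem}\label{curves}
Let $S$ be integral, normal and of finite type over $\zz$, with function field $K$. Suppose that $X\to S$ has relative dimension one. Then for every $\phi\in H(K)$ the good locus $U=U_\phi$ is affine over $S$.
\end{theorem}

\begin{proof}
\emph{Step 1: reductions.} The assertion is local for the \'etale topology on $S$. So we may assume that $D$ is a disjoint union of sections. We may also add further sections to $D$, disjoint from $x$, until $(X,D)$ is stable. By Lemma \ref{crit} this does not change $U$.

Let $Y_K$ be the smooth compactification of the connected component of the torsor $\phi$ that contains the point $y$. It is a geometrically connected Galois cover of $X_K$, say of degree $d$ and genus $h$. By Lemma \ref{aff}(i) we may replace $S$ by its normalization in a finite extension of $K$. So we may assume that the points of $Y_K$ above $D$ are rational. Let $m$ be their number.

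The torsor extends over $U$. By Abhyankar's lemma, $Y_K$ extends to a smooth projective curve over $U$, and its $m$ marked points extend to disjoint sections. This pointed curve is stable by the Riemann--Hurwitz formula. We obtain a morphism $U\to\Mbar_{h,m}$.

\smallskip
\emph{Step 2: a compactification.} Choose a scheme $Z$ with a finite surjective morphism $Z\to\Mbar_{h,m}$ \cite[16.6]{LMB}. Let $U'$ be the normalization of an irreducible component of $U\times_{\Mbar_{h,m}}Z$ that dominates $U$. Then $U'\to U$ is finite and surjective, and $U'\to U\times Z$ is finite.

Take the closure of the image of $U'$ in $S\times Z$, and let $T$ be its normalization in the function field of $U'$. Then $T\to S\times Z$ is finite, $T\to S$ is proper, and
\[
T\times_SU=U'.
\]
The morphism $T\to Z$ provides a stable pointed curve $Y\to T$ whose generic fiber is the base change of $Y_K$. Consider the line bundle
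\[
\mathcal L=\kappa_Y\otimes\kappa_{X_T}^{-d}
\]
on $T$. Its first factor is ample relative to $S$ by Theorem \ref{ample}. Its second factor is pulled back from $S$. Hence $\mathcal L$ is ample relative to $S$.

\smallskip
\emph{Step 3: the Hasse invariant.} Choose $\alpha$ and $\beta$ on $X_K$. Formula \eqref{hasse} defines a rational section $\Ha$ of $\mathcal L$. By Proposition \ref{local} it has no pole at any point of codimension one. Since $T$ is normal, $\Ha$ is a regular section.

Let $t\in T$ be a non-generic point, and let $V$ be a discrete valuation ring of the function field of $T$ with center $t$. Then $\Ha(t)\neq0$ if and only if $\ord_V\Ha=0$. By Proposition \ref{local} and Lemma \ref{crit}, this holds if and only if $\Spec V\to S$ factors through $U$, that is, if and only if $t\in U'$.

Thus $U'$ is the non-vanishing locus of a section of a relatively ample line bundle on the proper $S$-scheme $T$. So $U'$ is affine over $S$. By Lemma \ref{aff}(i), so is $U$.
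\end{proof}

\section{Affineness of the scheme of covers}

To pass to higher dimension we use all linear curve sections through $x$ at once. The general one passes through the generic point of a given fiber, and so it detects ramification there.

\begin{prop}\label{higher}
Theorem \ref{curves} holds in every relative dimension $n$.
\end{prop}

\begin{proof}
The case $n=0$ is trivial, so let $n\geq2$. We may assume that $S$ is affine. Embed $X$ into $\mathbb P^N_S$ by composing a closed immersion with the second Veronese map. Consider the Grassmannian over $S$ of linear subspaces $\Lambda$ of codimension $n-1$ through $x$. Let $P$ be its open subscheme where $X\cap\Lambda$ is a smooth curve and $D\cap\Lambda$ is finite \'etale.

Quadrics through a point define an immersion away from that point, and they generate its maximal ideal. So Bertini's theorem shows that the fibers of $P\to S$ are non-empty. Thus $P\to S$ is smooth and surjective with geometrically irreducible fibers. In particular $P$ is integral and normal.

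Let $C\to P$ be the universal linear section. It is a smooth projective curve with geometrically connected fibers, and it carries the section $x$ and the divisor induced by $D$. Over $X\setminus x$ the scheme $C$ is open in a Grassmannian bundle. Hence $C\to X$ is smooth away from $x$.

Pull $\phi$ back to the generic fiber of $C\to P$, and let $U_P\subset P$ be the good locus of this pullback. It is affine over $P$ by Theorem \ref{curves}. By faithfully flat descent it is enough to show that
\[
U_P=P\times_SU_\phi.
\]
The inclusion $\supset$ is clear.

Conversely, suppose that $U_P$ meets the fiber $P_s$, where $s\in S$ is not the generic point. Then $U_P$ contains the generic point of $P_s$. Let $V$ be a discrete valuation ring of $K$ with center $s$. Let $V'$ be the local ring of $P_V$ at the generic point of its special fiber. Then $\Spec V'\to P$ factors through $U_P$. So the pullback of $\phi$ is unramified at the generic point $\xi'$ of the special fiber of $C_V$.

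The morphism $C_V\to X_V$ is smooth at $\xi'$, and it maps $\xi'$ to $\xi$. Normalization commutes with smooth base change, and \'etaleness descends along faithfully flat maps. Hence $\phi$ is unramified at $\xi$. By Lemma \ref{crit} we get $s\in U_\phi$.
\end{proof}

\begin{proof}[Proof of Theorem A]
The assertion is local on $S$, and $H$ commutes with base change. By noetherian approximation we may assume that $S$ is affine and of finite type over $\zz$.

By Lemma \ref{aff}(i) we may replace $S$ by the normalizations of its irreducible components in finite extensions of their function fields. So we may assume that $S$ is integral and normal, and that all points of the generic fiber of $H$ are $K$-rational. Every connected component of $H$ meets the generic fiber. Therefore
\[
H=\coprod_{\phi\in H(K)}U_\phi.
\]
The union is finite, and each $U_\phi$ is affine over $S$ by Proposition \ref{higher}.
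\end{proof}

The following examples show that the hypotheses on $f$ and $G$ are needed.

\begin{counterexample}\label{ex1}
Let $\mu_5$ act on $\mathbb P^4_{\mathbb C}$ with weights $0,1,2,3,4$. The action is free outside the five coordinate points. Let $S$ be the variety of pairs of invariant quintic forms that cut out a normal surface $Y_s$. The quotients $X_s=Y_s/\mu_5$ form a flat projective family with normal fibers.

Each $Y_s$ is a complete intersection surface, hence simply connected. So $\pi_1(X_s)$ has order five if $Y_s$ contains no coordinate point, and it is trivial otherwise. Containing a given coordinate point means that two coefficients vanish. By Bertini's theorem, a general pair with this property defines a surface that is smooth away from that point, hence normal. So the fundamental group jumps along a non-empty subset of codimension two.
\end{counterexample}

\begin{counterexample}\label{ex2}
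The $\alpha_p$-torsors on an abelian variety over $\overline{\mathbb F}_p$ form a vector space whose dimension is the $a$-number. Let $S$ be the non-ordinary locus in a fine moduli space of principally polarized abelian surfaces. Then $S$ is a surface. The $a$-number equals two at the finitely many superspecial points, and it equals one elsewhere. So the analogue of Theorem B for Nori's fundamental group scheme is false.
\end{counterexample}

\section{Purity of the stratification by fundamental groups}

\begin{proof}[Proof of Theorem B]
Put $c(s)=|\Hom(\pi_s,G)|$. Neither $c(s)$ nor the isomorphism class of $\pi_s^G$ depends on a base point. A section $x$ exists \'etale locally on $S$, and then $c(s)$ is the number of geometric points of $H$ over $s$. Since $H$ is separated and \'etale over $S$, the function $c$ is lower semicontinuous.

Let $r=|\Hom(\Gamma,G)|$. Give the closed set $Z=\{c\leq r\}$ its reduced structure, and let $W\subset Z$ be the open subset $\{c=r\}$.

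We first show that $W$ is affine over $Z$. This can be checked \'etale locally, so we may assume that $x$ exists. Let $Q$ be the locus of tuples with pairwise distinct entries in the $r$-fold fiber product of $H_Z$ over $Z$. The diagonal of $H$ is open and closed, so $Q$ is open and closed in this product. By Theorem A, the scheme $Q$ is affine over $Z$. Its image is $W$. Moreover $H_W\to W$ is finite, because it is separated and \'etale with fibers of constant cardinality. Hence $Q\to W$ is finite and surjective. By Lemma \ref{aff}(i), the scheme $W$ is affine over $Z$, and therefore over $S$.

Clearly $S_\Gamma\subset W$. Suppose that $t$ specializes to $s$ and that both lie in $W$. Then every homomorphism $\pi_t\to G$ factors through the surjection $\pi_t\to\pi_s$, so $\pi_t^G\cong\pi_s^G$. Thus the isomorphism class of $\pi_s^G$ is constant on each irreducible component of $W$, and hence on each connected component. It follows that $S_\Gamma$ is open and closed in $W$.
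\end{proof}

\begin{corollary}\label{step}
Let $S$ be noetherian. Suppose that $t$ specializes to $s$ and that $\pi_t^G\not\cong\pi_s^G$. Then there is a point $u$ of codimension one in $\overline{\{t\}}$ that specializes to $s$ and for which $\pi_u^G$ is a proper quotient of $\pi_t^G$.
\end{corollary}

\begin{proof}
Replace $S$ by $\overline{\{t\}}$. The stratum containing $t$ is open and dense, it is affine over $S$, and it does not contain $s$. Let $u$ be the generic point of an irreducible component of its complement that passes through $s$. Now apply Lemma \ref{aff}(ii).
\end{proof}

\begin{proof}[Proof of Corollary C]
If $\pi_s\not\cong\pi_\eta$, then the surjection $\pi_\eta\to\pi_s$ is not injective. So some homomorphism from $\pi_\eta$ to a symmetric group $G$ does not factor through $\pi_s$, and then $\pi_s^G\not\cong\pi_\eta^G$. The converse implication is obvious.

Hence the set in question is the union, over all symmetric groups $G$, of the complements of the open strata. Each of these complements is empty or of pure codimension one, by Theorem B and Lemma \ref{aff}(ii).
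\end{proof}

\section{Applications}

\subsection{The kernel of specialization}

Let $S=\Spec A$, where $A$ is an excellent domain, and suppose that $x$ is given. Let $A^+$ be the integral closure of $A$ in an algebraic closure $\overline K$ of its fraction field. For each prime $\mathfrak q$ of $A^+$ the local ring $A^+_{\mathfrak q}$ is strictly henselian. So $\mathfrak q$ determines a specialization homomorphism out of $\pi_\eta$. Let $N_{\mathfrak q}\subset\pi_\eta$ be its kernel.

\begin{corollary}\label{kernel}
For every prime $\mathfrak m$ of $A^+$, the group $N_{\mathfrak m}$ is topologically generated by the groups $N_{\mathfrak q}$, where $\mathfrak q\subset\mathfrak m$ has height one.
\end{corollary}

\begin{proof}
These groups generate a closed normal subgroup $N\subset N_{\mathfrak m}$. It suffices to show that a homomorphism $\phi$ from $\pi_\eta$ to a finite group $G$ that kills $N$ also kills $N_{\mathfrak m}$.

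The point $\phi\in H(\overline K)$ is defined over the fraction field of a normal subring $A'\subset A^+$ that is finite over $A$. Let $U\subset\Spec A'$ be its good locus. Then $\phi$ kills $N_{\mathfrak q}$ if and only if $\mathfrak q\cap A'\in U$.

By going-down, every height one prime of $A'$ contained in $\mathfrak m\cap A'$ lifts to a height one prime contained in $\mathfrak m$. So all such primes lie in $U$. By Theorem A and Lemma \ref{aff}(ii), the prime $\mathfrak m\cap A'$ lies in $U$ as well.
\end{proof}

\subsection{Dimensions of strata}

Let $\lgth\Gamma$ denote the length of a chief series of a finite group $\Gamma$. For $G=\zz/p$ the following statement is the familiar bound on the codimension of a $p$-rank stratum.

\begin{corollary}
Let $S$ be an irreducible variety over a field, with generic point $\eta$. Then every irreducible component of $S_\Gamma$ has codimension at most $\lgth\pi_\eta^G-\lgth\Gamma$ in $S$.
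\end{corollary}

\begin{proof}
Let $s$ be the generic point of a component of codimension $c$. No proper generization of $s$ lies in $S_\Gamma$. Repeated use of Corollary \ref{step} therefore gives specializations $\eta=t_0,t_1,\dots,t_c=s$ such that each surjection $\pi_{t_i}^G\to\pi_{t_{i+1}}^G$ has a non-trivial kernel. Each step lowers the length by at least one.
\end{proof}

\subsection{Extension of covers over a normal base}

\begin{proof}[Proof of Theorem D]
Necessity is clear. Conversely, let $T\to S$ be a $G$-torsor extending $x^*Y$. After base change to $T_W$ the torsor $Y$ has a tautological point over $x$. So it defines an $S$-morphism $T_W\to H$.

The scheme $T$ is normal, and $T\setminus T_W$ has codimension at least two. Hence regular functions extend from $T_W$ to $T$, locally over $S$. Since $H$ is affine over $S$, the morphism $T_W\to H$ extends to $T$. In other words, the base change of $Y$ extends to a tame torsor over $X^\circ_T$.

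On a normal scheme, restriction of finite \'etale covers to a dense open subset is fully faithful. So the descent datum for $T_W\to W$ extends as well, and the extended torsor descends to $X^\circ$.
\end{proof}

\subsection{Reduction of Hurwitz spaces}

\begin{proof}[Proof of Corollary E]
The scheme $H_\qq$ is finite over $S_\qq$ by Proposition \ref{groth}. The scheme $H$ is normal, and it is separated and quasi-finite over $S$. By Zariski's main theorem it is a dense open subscheme of $\overline H$. The inclusion is affine by Theorem A.

By Lemma \ref{aff}(ii), each irreducible component of $\overline H\setminus H$ has codimension one. It contains no point of characteristic zero, so it is a component of some fiber $\overline H_{\fp}$. Since $\overline H\to S$ is finite and $S$ is normal, its image is a closed subset of codimension one in $S$. This image is therefore a component of $S_{\fp}$.
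\end{proof}

\begin{remark}
Let $S$ be \'etale over the moduli stack of smooth pointed curves over $\zz$. Then $H$ is a Hurwitz space of tame covers. The points of $\overline H\setminus H$ come from covers in characteristic zero that have bad reduction although the pointed base curve has good reduction. Corollary E says that each such point is a specialization of a point of bad reduction lying over the generic curve of characteristic $p$.

In genus zero one can take for $S$ the affine scheme $\mathcal M_{0,n+1}$, with the last marked point as $x$. By Theorem A, the Hurwitz space of pointed tame $G$-covers of the projective line is then an affine scheme over $\zz$, with no prime inverted.
\end{remark}

\end{document}
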